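\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\C{\mathbb C}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cG{\mathcal G}
\def\cH{\mathcal H}\def\cJ{\mathcal J}\def\cK{\mathcal K}\def\cL{\mathcal L}
\def\cN{\mathcal N}\def\cR{\mathcal R}\def\cT{\mathcal T}\def\fM{\mathfrak M}
\def\one{\mathbf 1}\def\qq{\mathbf q}\def\eps{\varepsilon}
\def\Sym{\operatorname{Sym}}

\begin{document}
\title{Renormalons as insertions of local operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the BPHZ renormalised perturbation series of the massive $O(N)$ symmetric $\phi^4$ model on $\R^4$. For any $R$ and all large enough $N$, we show that its Borel transform can be continued along every path of length less than $R$ that avoids the positions of the ultraviolet renormalons. The alien derivative at the $k$th of these positions is a non-zero insertion of local operators of dimension at most $4+2k$. This proves a conjecture of Parisi from 1978 for these values of $N$. The results concern the sum of all diagrams at finite $N$.

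The proof uses two operations that are compatible with the addition of counterterms: changing the covariance, and changing the base point in the Borel plane. In both cases, the centring condition that characterises the BPHZ prescription determines the outcome.
\end{abstract}

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

In the late seventies, Lautrup \cite{Lau} and 't~Hooft \cite{tH} noticed that a renormalised perturbation series may diverge for a reason unrelated to the number of Feynman diagrams. Renormalisation turns a chain of $L$ bubbles into the $L$th power of a logarithm. When such a chain sits inside a convergent diagram, large momenta contribute integrals like
\[
\int_1^\infty\big(\tfrac12\log x\big)^L x^{-1-k}\,dx=\frac{L!}{k\,(2k)^L}\;,\qquad k=1,2,\ldots
\]
Dividing by $L!$ and summing against $t^L$ produces a pole at $t=2k$. These poles are the \emph{ultraviolet renormalons}. In the $\phi^4$ model they lie on the positive axis, where they obstruct Borel summation.

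Parisi \cite{Par} proposed a description of these singularities for the full theory. Seen from outside, a subdiagram carrying a very large momentum is a polynomial in the remaining momenta, so it looks like a new vertex. He conjectured that the singular part at $t=2k$ of \emph{every} Green's function is obtained by inserting local operators of dimension $4+2k$, with coefficients that do not depend on the Green's function. In a massive theory, some of this dimension can be carried by powers of the mass. The conjecture underlies the usual treatment of power corrections, see the review \cite{Ben}.

The published rigorous results that we know of stop short of the first renormalon. De Calan and Rivasseau \cite{dCR} showed that the Borel transform converges near the origin, and Keller \cite{Kel} and Kopper \cite{Kop} gave proofs by flow equations. Building on \cite{MNRS}, David, Feldman and Rivasseau \cite{DFR} showed that its radius of convergence is at least $2$ in our units. The work closest to ours is that of Berg\`ere and David \cite{BD}. They derived Parisi's statement from Symanzik's expansion in the cutoff, an argument which they could justify order by order in $1/N$. There are also results for truncated Dyson--Schwinger equations \cite{BC} and numerical ones for a tropical model \cite{BP}. For the full series, even the presence of renormalons has been disputed \cite{Sus}. The difficulty is that renormalised diagrams have both signs, so that no subfamily of them controls the sum.

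The aim of this article is to prove Parisi's conjecture for the $O(N)$ model when $N$ is large but finite. The argument has a parallel in the work of Bruned, Hairer and Zambotti \cite{BHZ} on singular stochastic PDEs. Their models are transformed in two ways, by counterterms and by recentring. They enlarge the structure by a decoration that keeps track of the degree, after which the two operations commute \cite[Sec.~5.5]{BHZ}. They also show that the BPHZ renormalisation is the only point of its orbit that is centred \cite[Sec.~6.3]{BHZ}. A transformation compatible with counterterms can therefore be identified by testing it on finitely many elements of low degree.

Our argument has a similar structure, but is infinitesimal, so we will not need Hopf algebras of forests. In this analogy, the role of the extra decoration is played by a mass parameter $\mu$ of degree two. The role of recentring is played first by a change of covariance, and then by \'Ecalle's alien derivative, which moves the base point of the Borel plane from $0$ to $2k$.

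\subsection{A general scheme}

The argument has four steps.
\begin{itemize}
\item \emph{Algebraic step.} A change of covariance acts by a heat operator, up to counterterms that are fixed by centring. This gives a closed equation for the renormalised series.
\item \emph{Analytic step.} In the Borel plane, this is a convolution equation whose linear part is invertible away from $t=2,4,\ldots$. One term is unbounded in the number of legs. It carries a factor $1/N$, and this is why we can solve the equation for large $N$.
\item \emph{Second algebraic step.} An alien derivative solves the linearised equation modulo local insertions. Once it has been centred, it vanishes.
\item \emph{Non-degeneracy.} The singular parts are holomorphic in $1/N$, and their first Taylor coefficient can be computed.
\end{itemize}
Several tools come from elsewhere. Our closed equation combines Polchinski's equation \cite{Pol} with Lowenstein's derivation of the Callan--Symanzik equation \cite{Low}. Expanding its solution in the running coupling goes back at least to \cite{Wie}. The third step is an instance of \'Ecalle's bridge equation \cite{Eca}, and our treatment of convolutions follows Sauzin \cite{Sau15}.

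\subsection{Overview of results}

Consider a field $\phi\colon\R^4\to\R^N$ with covariance $1/(p^2+1)$ and interaction $\frac g{4N}\int(\phi\cdot\phi)^2$, renormalised at zero momentum. Set
\begin{equation}\label{e:b0}
\nu=\frac1N\;,\qquad b_0=\frac{1+8\nu}{8\pi^2}\;,
\end{equation}
so that $b_0$ is the one-loop coefficient of the beta function. For a series $f=\sum_{L\ge0}f_Lg^L$, write
\begin{equation}\label{e:borel}
\hat f(t)=\sum_{L\ge1}f_L\,b_0^{-L}\frac{t^{L-1}}{(L-1)!}\;.
\end{equation}
Let $v_n$ be the connected amputated $2n$-point function. Let $v_O=(v_{O,n})_n$ be the same functions with one insertion of a local operator $O$ at zero momentum. Both are defined in Section~\ref{s:ren}.

Fix an even integer $R\ge4$. We show that there is $N_R$ such that the following holds for all $N\ge N_R$, all $n$, all external momenta bounded by $R$, and all $\omega=2k$ with $0<\omega<R$.
\begin{enumerate}
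\item The series $\hat v_n$ converges for $|t|<2$. It can be continued along every path of length less than $R$ which leaves the origin and avoids $0,2,4,\ldots$ (Theorem~\ref{t:cont}).
\item There are singularities $\check c_O$, independent of $n$ and of the momenta, such that the alien derivative at $\omega$ is
\[
\Delta_\omega\hat v_n=\sum_{6\le\dim O\le4+\omega}\check c_O\cdot v_{O,n}\;,
\]
where the product is convolution in the Borel plane (Theorem~\ref{t:parisi}).
\item This alien derivative is not zero (Theorem~\ref{t:nonzero}).
\end{enumerate}
The constant $N_R$ is not explicit and depends on $R$. In particular, we prove nothing about $N=1$. We also do not compute the exponents of the $\check c_O$.

Section~\ref{s:paths} contains general facts about convolutions, and Section~\ref{s:ren} describes the counterterms for an arbitrary covariance. In Section~\ref{s:flow} we specialise to one family of covariances. Sections~\ref{s:cont} and~\ref{s:main} contain the main results. From now on $R$ is fixed, and implicit constants depend only on $R$ unless stated otherwise.

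\section{Paths and convolution algebras}\label{s:paths}

Under \eqref{e:borel}, the product of two series without constant term becomes the convolution $\hat f*\hat f'(t)=\int_0^t\hat f(z)\hat f'(t-z)\,dz$. The series $gf$ becomes $b_0^{-1}(f_0+1*\hat f)$, and $g^2\partial_g$ becomes multiplication by $t/b_0$.

\subsection{Norms}

Let $\Omega=\{0,2,4,\ldots\}$ and $\eta(t)=\operatorname{dist}(t,\Omega)$. Fix two parameters $\Lambda>0$ and $A\ge1$.

\begin{definition}
A \emph{path} is a Lipschitz map $\gamma\colon[0,1]\to\C\setminus\Omega$ with $|\gamma(0)|\le1$. We set
\[
\ell(\gamma)=|\gamma(0)|+\int|d\gamma|\;,\qquad\Lambda(\gamma)=\int\frac{|d\gamma|}{\eta(\gamma)}\;,
\]
and call $\gamma$ \emph{admissible} if $\ell(\gamma)<R$ and $\Lambda(\gamma)<\Lambda$. Let $f$ be holomorphic near the closed unit disc, with values in a Banach space, and continuable along all admissible paths. We write $f(\gamma)$ for its value at the end of $\gamma$ and set
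\[
|f|_n=\sup_{\gamma\text{ admissible}}\frac{\|f(\gamma)\|}{e^{n\ell(\gamma)}\,\varpi(A\ell(\gamma))}\;,\qquad\varpi(y)=\frac{e^y}{(4+y)^2}\;.
\]
\end{definition}

These norms are complete, they decrease in $n$ and $A$, and $|f|_n\le e^R|f|_{n+1}$. Since $\eta=1$ on the unit circle, admissible paths stay at distance at least $e^{-\Lambda}$ from $\Omega\setminus\{0\}$. Every path of length less than $R$ is admissible for some $\Lambda$.

\begin{lemma}\label{l:conv}
For $n\ge\max(n_1,n_2)$, one has
\[
|f*f'|_n\le\frac{2e^\Lambda}A\,|f|_{n_1}|f'|_{n_2}\;,\qquad|1*f|_n\le\frac2{A+n}\,|f|_n\;.
\]
\end{lemma}

\begin{proof}
Since $(\log\varpi)'\ge\frac12$, the second bound follows by integrating along $[0,\gamma(0)]$ and then along $\gamma$. For the first we deform the contour as in \cite{Sau15}. Put $a=\gamma(0)$ and, for $\theta\in[0,1]$, let $z_\theta$ solve
\[
\dot z=\frac{\eta(z)}{\eta(z)+\eta(\gamma-z)}\,\dot\gamma\;,\qquad z(0)=\theta a\;.
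\]
The set $\Omega$ is stable under addition. Hence the denominator is at least $\eta(\gamma)$, and the fraction is Lipschitz in $z$ with constant $1/\eta(\gamma)$. For $\omega\in\Omega$, both $z=\omega$ and $z=\gamma-\omega$ solve the differential equation. Therefore $z_0=0$, $z_1=\gamma$, and both $z_\theta$ and $\gamma-z_\theta$ avoid $\Omega$ when $0<\theta<1$.

The lengths of these two paths add up to $\ell(\gamma)$, and
\[
\Lambda(z_\theta)=\Lambda(\gamma-z_\theta)=\int\frac{|d\gamma|}{\eta(z_\theta)+\eta(\gamma-z_\theta)}\le\Lambda(\gamma)\;.
\]
Both are thus admissible. By Cauchy's theorem, $f*f'$ continues along $\gamma$ and
\[
(f*f')(\gamma)=\int_0^1f(z_\theta)\,f'(\gamma-z_\theta)\,\partial_\theta z_\theta(1)\,d\theta\;.
\]
Gronwall's lemma gives $|\partial_\theta z_\theta|\le|a|e^\Lambda$. The two lengths are at least $\theta|a|$ and $(1-\theta)|a|$, so the claim follows from $\varpi(y)\varpi(y')\le4\varpi(y+y')\big((4+y)^{-2}+(4+y')^{-2}\big)$.
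\end{proof}

\subsection{Singularities}\label{s:sing}

Fix $\omega=2k<R$ and $\rho=1/(4R)$. For $e\in\{\pm\}^{k-1}$, let $\gamma_e$ follow the real axis from $1$ to $\omega-\rho$. It avoids $2j$ along an upper or lower half circle of radius $\rho$, according to the sign $e_j$. Write $f_e$ for the continuation of $f$ along $\gamma_e$.

A \emph{major} is a holomorphic function of $\zeta=-\varrho e^{i\vartheta}$ on the sector $0<\varrho\le\rho$, $|\vartheta|\le3\pi/2$. Two majors are equivalent, written $\equiv$, if their difference extends holomorphically to the disc $|\zeta|\le\rho$. A \emph{singularity} is an equivalence class. The alien derivative $\Delta_\omega f$ is the class of
\begin{equation}\label{e:alien}
\check f(\zeta)=\sum_e\frac{e_+!\,e_-!}{k!}\,f_e(\omega+\zeta)\;,
\end{equation}
where $e_\pm$ counts the signs $\pm$ in $e$. All the paths involved have length less than $R$. For a series $f$, we write $\check f$ for the major \eqref{e:alien} of $\hat f$.

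If $\check c$ is a major and $\hat f$ is holomorphic on the unit disc, we set
\begin{equation}\label{e:module}
(\check c\cdot f)(\zeta)=f_0\,\check c(\zeta)+\int_{-\rho}^\zeta\check c(z)\,\hat f(\zeta-z)\,dz\;.
\end{equation}
This respects $\equiv$ and turns majors into a module over such series. One has
\[
\zeta\,(\check c\cdot f)=(\zeta\check c)\cdot f+\check c\cdot(b_0g^2\partial_gf)\;.
\]
We use the following theorem of \'Ecalle \cite{Eca}, see also \cite{Sau06}: if $\hat f$ and $\hat f'$ can be continued along all paths, of any length, then
\begin{equation}\label{e:leibniz}
(ff')\check{\ }\equiv\check f\cdot f'+\check f'\cdot f\;.
\end{equation}
This remains true for limits of such functions in the norms above, provided that the convergence holds for every $\Lambda$. Indeed, the difference of the two sides is holomorphic on the disc, so it is controlled by its values on the circle $|\zeta|=\rho$.

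\section{Counterterms and local insertions}\label{s:ren}

\subsection{Kernels}

We encode an $O(N)$-invariant, Euclidean invariant functional by a family of \emph{kernels} $w=(w_n)_{n\ge1}$ through
\begin{equation}\label{e:kernels}
\sum_{n\ge1}\frac1{2n}\Big(\frac gN\Big)^{n-1}\int w_n(p_1,\ldots,p_{2n})\prod_{i=1}^n\big(\phi(p_{2i-1})\cdot\phi(p_{2i})\big)\;.
\end{equation}
The integral runs over $\sum p_i=0$, and momentum integrals include the usual powers of $2\pi$. The kernel $w_n$ is $O(4)$-invariant, and symmetric under permutations of the pairs and within each pair. We write $\Sym$ for the average over these permutations.

Let $G(p)$ be a radial Schwartz function, and let $\xi$ be a centred Gaussian field with independent components of covariance $G$. Given an action $S$, define $V[G,S]$ by
\[
e^{-V(\phi)}=\mathbf E\,e^{-S(\phi+\xi)}
\]
up to an additive constant. This is understood as the sum over connected Feynman graphs. In the normalisation \eqref{e:kernels}, the kernels of $V$ are series in $g$ whose coefficients are polynomials in $\nu$. We may therefore allow complex $\nu$, and by multilinearity also complex $G$.

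\begin{definition}
A homogeneous polynomial kernel of order $i$ with $2n$ legs has \emph{degree} $2n+i$. This is the dimension of the corresponding operator, and it is even. We write $\cT_D$ for the span of the kernels of degree at most $D$, and $\cN_D$ for the projection onto $\cT_D$ given by Taylor expansion at zero momentum. The space $\cT_4$ is spanned by $\one$, $p^2\one$ and $\qq$, where $\one$ and $\qq$ are the constant kernels $1$ with two and four legs.
\end{definition}

Write $DV(S)$ for the derivative of $V$ with respect to the action. If $S=\qq+O(g)$, then at order $g^0$ the map $\cN_DDV(S)$ is the identity on $\cT_D$ plus terms that add legs. It is thus invertible, and the following definition makes sense.

\begin{definition}
Let $S\in\qq+g\cT_4[[g]]$ be the unique action such that $v=V[G,S]$ is \emph{centred}, meaning that $\cN_4v=\qq$. For even $D\ge4$ and $O\in\cT_D$, let $S_O\in\cT_D[[g]]$ be the unique element such that $v_O=DV(S)S_O$ satisfies $\cN_Dv_O=O$. We write $W$ for the linear map $O\mapsto v_O$, and $\fM_D$ for its image of $\cT_D[[g]]$. Elements of $\fM_D$ are called \emph{local insertions}.
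\end{definition}

Note that $\fM_4\subset\fM_D$, and that $w=W\cN_Dw$ for every $w\in\fM_D$. The $v_O$ differ from Zimmermann's normal products by a change of basis.

Let $\cG$ be the space of smooth radial functions with $|\partial^iG(p)|\lesssim_i(1+|p|)^{-2-|i|}$. We use the BPHZ theorem in the following form.

\begin{theorem}[\cite{Zim69,Zim73,Hai}]\label{t:bphz}
Each coefficient of $v_n$ and $v_{O,n}$ is a finite sum of multilinear forms in $G$ with values in the smooth functions of the momenta. For some $\kappa>0$, these forms are continuous for the seminorms $\sup_p(1+|p|)^{2-\kappa+|i|}|\partial^iG(p)|$. In particular, $v$ and $v_O$ extend to $G\in\cG$ by removing a smooth cutoff.
\end{theorem}

The continuity is \cite[Thm~3.1]{Hai} for covariances supported in a ball in position space. Rapidly decaying tails are covered by a dyadic decomposition, using multilinearity and scaling. For $G=1/(p^2+1)$, we obtain the series of the introduction.

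\subsection{Changes of covariance}

For a radial Schwartz function $C$, let $\partial_C$ denote the derivative with respect to $G$ in the direction $C$. At fixed action, one has the heat equation $\partial_CV=\frac12\operatorname{Tr}(CV'')-\frac12V'CV'$. In terms of kernels, its right hand side is
\[
\cH_C(w)=g\cA_Cw-B_C(w,w)\;,
\]
where, with $P=p_1+\cdots+p_{2n_1-1}$,
\begin{align*}
(\cA_Cw)_n&=n\int_qC(q)\Big[w_{n+1}(q,-q,p_1,\ldots,p_{2n})+2\nu n\Sym w_{n+1}(p_1,q,-q,p_2,\ldots,p_{2n})\Big]\;,\\
B_C(w,w')_n&=n\sum_{n_1+n_2=n+1}\Sym\Big[w_{n_1}(p_1,\ldots,p_{2n_1-1},-P)\,C(P)\,w'_{n_2}(P,p_{2n_1},\ldots,p_{2n})\Big]\;.
\end{align*}
The two terms in $\cA_C$ come from contracting two legs in the same pair or in different pairs. We also set
\[
(M_fw)_n=\sum_{i=1}^{2n}f(p_i)\,w_n\;,\qquad E=g\partial_g+n-1\;,\qquad\cD=2n-4+p\cdot\partial_p\;.
\]
The operator $E$ is $g\partial_g$ acting on \eqref{e:kernels}. The operator $\cD$ multiplies a kernel of degree $d$ by $d-4$.

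Under the measure tilted by $e^{-S(\phi+\xi)}$, the field $\xi$ has mean $-GV'$ and covariance $G-GV''G$. For $h\in\{1,p^2\}$, this gives
\begin{equation}\label{e:quad}
DV(S)(h\one)=h\one-M_{Gh}v-\cH_{GhG}(v)\;.
\end{equation}

The next result says that changing the covariance is compatible with counterterms. For a kernel-valued function $w$ of $G$, set
\[
T_C(w)=\partial_Cw-\cH_C(w)\;,\qquad X_h(w)=h\one-M_{Gh}w-\partial_{GhG}w\;.
\]
Below, $\eps$ is a formal variable with $\eps^2=0$.

\begin{proposition}\label{p:commute}
Let $G\in\cG$, let $C$ be smooth, radial and compactly supported, and let $h\in\{1,p^2\}$. Then $Ev$, $X_h(v)$ and $T_C(v)$ belong to $\fM_4$. Let $F$ be a linear combination of such operations with coefficients in $\C[[g]]$. If $F(v)=0$, then $F(v+\eps v_O)\in\eps\fM_D$ for every $O\in\cT_D$.
\end{proposition}

\begin{proof}
First let $G$ be a Schwartz function. By the chain rule and \eqref{e:quad}, the three expressions are the images under $DV(S)$ of $ES$, $h\one-\partial_{GhG}S$ and $\partial_CS$. These all lie in $\cT_4[[g]]$. The same computation for the action $S+\eps S_O$ gives
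\[
F(v+\eps v_O)=DV(S+\eps S_O)(S'+\eps S'')\;,\qquad S'\in\cT_4[[g]]\;,\quad S''\in\cT_D[[g]]\;.
\]
If $F(v)=0$, then $S'=0$, so this equals $\eps DV(S)S''\in\eps\fM_D$.

Now approximate $G\in\cG$ by smooth cutoffs. All terms converge by Theorem~\ref{t:bphz}, and the identity $w=W\cN_Dw$ passes to the limit. By centring, $\cN_4Ev=\qq$ and $\cN_4X_h(v)=h\one-4G(0)h(0)\qq$. These three elements form a basis of $\cT_4$. A relation $F(v)=0$ is therefore determined by the coefficients of the $T_C$, continuously in $G$. It is thus a limit of relations that hold with a cutoff, and the claim follows.
\end{proof}

Rescaling the momenta or the field preserves locality and the centring conditions. If $O$ has degree $d_O$ and $2n_O$ legs, then $w=v+\eps v_O$ therefore satisfies
\begin{equation}\label{e:scaling}
\partial_{(2+p\cdot\partial_p)G}\,w=\cD w-\eps(d_O-4)v_O\;,\qquad\partial_Gw=(2E-n)w-\eps(n_O-2)v_O\;.
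\end{equation}

\section{A specific setting suitable for the Borel transform}\label{s:flow}

\subsection{The extended family}

Fix a smooth radial function $0\le r\le1$ with $r=1$ for $|p|\le2$ and $r=0$ for $|p|\ge3$. From now on,
\[
G=G_\mu=\frac1{p^2+r+\mu(1-r)}\;.
\]
This is holomorphic for $|\mu|<3$ and satisfies $G(0)=1$. The physical covariance is $G_1$. The two functions
\[
C_0=(2+p\cdot\partial_p+2\mu\partial_\mu)G=G^2\big(2r-(1-\mu)\,p\cdot\partial_pr\big)\;,\qquad C_1=rG^2
\]
vanish for $|p|\ge3$. We abbreviate $\cA_i=\cA_{C_i}$, and similarly $B_i$ and $\cH_i$. The operator
\[
\cL=\cD+2\mu\partial_\mu
\]
is the grading in which $\mu$ has degree two. With $h=p^2+\mu$, define
\begin{align*}
Z&=\cL v-\cH_0(v)\;,&Z_1&=\partial_\mu v+\one-M_Gv-\cH_1(v)\;,\\
Z_0&=Ev\;,&Z_2&=nv+h\one-M_{Gh}v+(1-\mu)\cH_1(v)\;.
\end{align*}
Write $v^0$ for the coefficient of $g^0$ in $v$, which is the sum over trees.

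\begin{proposition}\label{p:flow}
There are scalar series $\alpha_0,\alpha_1,\alpha_2$, depending on $\mu$ and $\nu$, such that
\begin{equation}\label{e:flow}
\cE(v):=Z-g(\alpha_0Z_0+\alpha_1Z_1+\alpha_2Z_2)=0\;.
\end{equation}
They are determined by
\begin{equation}\label{e:alpha}
\alpha_0\qq+\alpha_1(\one-4\qq)+\alpha_2\big(h\one+(2-4\mu)\qq\big)=-\cN_4\cA_0v+g\big(\alpha_1-(1-\mu)\alpha_2\big)\cN_4\cA_1v\;.
\end{equation}
The constant term of $\alpha_0$ is $b(\mu)=2(1+8\nu)\int C_0G$, and $b(0)=b_0$. The derivative $\cE'$ of $\cE$ at $v$, taken at fixed $\alpha$, maps each $v_O$ into $\fM_D$.
\end{proposition}

\begin{proof}
We have $\partial_\mu G=C_1-G^2$ and $G=hG^2+(1-\mu)C_1$. Together with \eqref{e:scaling}, this gives
\[
Z=T_{C_0}(v)\;,\qquad Z_1=X_1(v)+T_{C_1}(v)\;,\qquad Z_2=X_h(v)-(1-\mu)T_{C_1}(v)+2Ev\;.
\]
So $Z$ and the $Z_i$ belong to $\fM_4$, and \eqref{e:flow} holds if and only if it holds after applying $\cN_4$. By centring, $\cN_4$ annihilates $\cL v$, $\partial_\mu v$ and $B_i(v,v)$. This yields \eqref{e:alpha}, whose left hand side is invertible with an inverse that is polynomial in $\mu$. The last claim follows from Proposition~\ref{p:commute}, since the extra terms in \eqref{e:scaling} lie in $\eps\fM_D$.

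To compute $b$, use $v^0_1=0$, $v^0_2=1$ and $v^0_3=-3\Sym G(p_1+p_2+p_3)$. Set $I=\int C_0$ and $J=\int C_0G$. Then
\[
\cN_4\cA_0v^0=(1+2\nu)I\,\one-2\big[(J+2I)+4\nu(2J+I)\big]\qq\;.
\]
At order $g^0$ we thus find $\alpha_2=0$, $\alpha_1=-(1+2\nu)I$ and $\alpha_0=2(1+8\nu)J$. For $\mu=0$, one has $2J=\int(4+q\cdot\partial_q)G^2=1/(8\pi^2)$ by the divergence theorem.
\end{proof}

Write $v=v^0+u$ and $\alpha=\alpha^0+a$, where $\alpha^0$ is the constant term. Then \eqref{e:flow} reads
\begin{equation}\label{e:u}
\cJ u=g\cA_0v-B_0(u,u)+a_0\,g^2\partial_gu+g\big[\alpha_0(n-1)v+\alpha_1Z_1+\alpha_2Z_2\big]\;,
\end{equation}
where
\[
\cJ=\cL+2B_0(v^0,\cdot)-b(\mu)\,g^2\partial_g\;.
\]
Since $v^0_1=0$, the operator $B_0(v^0,\cdot)$ strictly increases the number of legs, and $\cJ$ preserves $\ker\cN_D$. We have $\cE'=\cJ-\cK$, where $\cK$ is the derivative in $u$ of the right hand side of \eqref{e:u}. Every term of $\cK$ has positive order in $g$.

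\subsection{Graded norms}

Set $m=R+4$. We restrict $w_n$ to the convex set $\{\sum p_i=0,\ |p_i|\le R\}$. The operators $\cA_i$ and $B_i$ respect this restriction, since the $C_i$ vanish for $|p|\ge3$. Call a direction \emph{elementary} if it adds a coordinate vector to one momentum and subtracts it from another. Let $\|w_n\|$ be the supremum of all derivatives of order at most $m$ in elementary directions. Expanding $w_n=\sum_j\mu^jw_{n,j}$, we define for $\sigma>0$ a strong and a weak norm by
\[
\|w\|_{\rm s}=\sum_{n,j}\sigma^n\Big(1+\frac jn\Big)\|w_{n,j}\|\;,\qquad\|w\|_{\rm w}=\sum_{n,j}\frac{\sigma^n}n\,\|w_{n,j}\|\;.
\]
For scalars we use the sum of the absolute values of the Taylor coefficients in $\mu$. All these norms control the value at $\mu=1$.

An elementary direction induces an elementary or zero direction in each factor of $B_i$. The Leibniz rule thus gives bounds that are uniform in $n$:
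\begin{equation}\label{e:bounds}
\begin{gathered}
\|B_i(w,w')\|_{\rm w}\lesssim\sigma^{-1}\|w\|_{\rm s}\|w'\|_{\rm s}\;,\qquad\sum_j\|(\cA_iw)_{n,j}\|\lesssim n(1+|\nu|n)\sum_j\|w_{n+1,j}\|\;,\\
\|\partial_\mu w\|_{\rm w}+\|nw\|_{\rm w}+\|M_Gw\|_{\rm w}+\|M_{Gh}w\|_{\rm w}\lesssim\|w\|_{\rm s}\;.
\end{gathered}
\end{equation}

For $n\ge3$, the operator $\cL$ is inverted on the $(n,j)$ component by $\int_0^1\tau^{2n+2j-5}w_{n,j}(\tau p)\,d\tau$. This gains a factor $1/(2n+2j-4)$. The equation $\cL v^0=-B_0(v^0,v^0)$ therefore gives $y_n\lesssim\sum y_{n_1}y_{n_2}$ for $y_n=\sum_j(1+j/n)\|v^0_{n,j}\|$, where $n_1+n_2=n+1$ and $n_i\ge2$. So $y_n$ grows at most geometrically, and $\|v^0\|_{\rm s}\lesssim\sigma^2$ for small $\sigma$.

\begin{lemma}\label{l:res}
There is $\sigma_0>0$ such that the following holds for $\sigma\le\sigma_0$. Let $4\le D\le R+2$ be even and let $|s|+|t|\le R$. Assume that $s+t$ is at distance at least $\delta>0$ from $\{D-2,D,D+2,\ldots\}$. Then
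\[
\cL+2B_0(v^0,\cdot)-s-t\,b(\mu)/b_0
\]
is invertible on $\ker\cN_D$. Its inverse $\cR_{s,t}$ is holomorphic in $t$, independent of $\nu$, and does not decrease $n$. It is bounded from the weak to the strong norm, uniformly for given $\delta$ and $\sigma$. On kernels with $w_n=0$ for $n\le m$, the bound depends only on $R$.
\end{lemma}

\begin{proof}
We first invert $\cL-z$, with $z=s+t$, on the component $(n,j)$. Put $\lambda=2n+2j-4$. If $n>m$, then $\lambda-R\ge n+j$. The inverse is
\begin{equation}\label{e:inverse}
f\mapsto\int_0^1\tau^{\lambda-z-1}f(\tau p)\,d\tau\;,
\end{equation}
and its norm is at most $1/(n+j)$.

If $n\le m$, write $f=\cN_{R+4}f+f^\flat$. On the polynomial part, $\cL$ is diagonal with even eigenvalues that are at least $D-2+2j$. The remainder vanishes at the origin to order $i=\max(R+5-2n,0)\le m$, so that $\|f^\flat(\tau\,\cdot)\|\lesssim\tau^i\|f\|$. Since $\lambda+i\ge R+1+2j$, the integral \eqref{e:inverse} converges for $f^\flat$. The inverse thus has norm $\lesssim_\delta1/(1+j)$. The operator is injective, because a kernel that it annihilates is homogeneous of order $z-\lambda$, and so has to be one of the polynomial eigenvectors.

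Next write $b(\mu)/b_0=1+2\mu\Phi'(\mu)$, where $\Phi$ is holomorphic for $|\mu|<3$ and independent of $\nu$. Then
\[
\cL-s-t\,b/b_0=e^{t\Phi}(\cL-z)e^{-t\Phi}\;,
\]
and the Taylor coefficients of $e^{\pm t\Phi}$ are $O(2^{-j})$. So the inverse $\cR^0$ of this operator obeys the same bounds. Finally, set
\[
\cR_{s,t}=\sum_{i\ge0}\big(-2\cR^0B_0(v^0,\cdot)\big)^i\,\cR^0\;.
\]
Each factor increases $n$. After $m$ steps, each further factor therefore has norm $\lesssim\sigma$, and the series converges if $\sigma_0$ is small.
\end{proof}

We fix $\sigma\le\sigma_0/2$, so that $\|v^0\|_{\rm s}$ is also finite with $2\sigma$ in place of $\sigma$.

\section{Continuation of the Borel transform}\label{s:cont}

For Borel transforms, we define the strong and weak norms by replacing $\|w_{n,j}\|$ with $|\hat w_{n,j}|_n$. Scalars are measured with $|\cdot|_1$. The bounds of Section~\ref{s:flow} were obtained by estimating each component of the output by components of the input, uniformly in $t$. They therefore carry over. The only operators that decrease $n$ are the $\cA_i$, and this costs a factor $e^R$.

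\begin{theorem}\label{t:cont}
There is $\nu_R>0$ with the following property. For every $\Lambda$ there is $A$ such that, for all complex $|\nu|\le\nu_R$, the functions $\hat u$ and $\hat a$ continue along all admissible paths and $\|\hat u\|_{\rm s}+\|\hat a\|<\infty$. They depend holomorphically on $\nu$. They are limits, in these norms, of functions that can be continued along all paths.
\end{theorem}

\begin{proof}
We take $\nu_R\le1/16$, so that $b_0^{-1}$ is bounded. Since $\cN_4\cJ u=0$, we may apply $1-\cN_4$ to the right hand side of \eqref{e:u}. After the Borel transform, we then apply $\cR_{0,t}$ with $D=4$. Along admissible paths, Lemma~\ref{l:res} applies with $\delta=e^{-\Lambda}$. Together with \eqref{e:alpha}, this gives a fixed point problem $(\hat u,\hat a)=\mathfrak F(\hat u,\hat a)$.

The term $\mathfrak F(0)$ comes from a polynomial in $g$ built from $v^0$ and $\alpha^0$. Its norm is bounded independently of $A$, by our choice of $\sigma$. We work on a ball whose radius is twice this bound.

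Consider first the term $g\cA_0u$. By \eqref{e:bounds} and the second bound of Lemma~\ref{l:conv}, its component with $2n$ legs maps the strong norm to the weak norm with a factor
\begin{equation}\label{e:key}
\lesssim\frac{1+|\nu|n}{A+n}\le\frac1A+|\nu|\,\frac n{A+n}\;.
\end{equation}
For $n\le m$ this is $O(1/A)$. For $n>m$ it is at most $1/A+|\nu|$, and on these components the bound on $\cR_{0,t}$ does not depend on $\Lambda$. We can therefore choose $\nu_R$, \emph{independently of $\Lambda$}, such that this term has Lipschitz constant at most $1/4+O_\Lambda(1/A)$.

The terms of \eqref{e:u} that contain $\cA_1$ carry two factors of $g$. One of them compensates the growth in $n$ as in \eqref{e:key}, and the other gains $1/A$. Every other term of \eqref{e:u} that depends on $(u,a)$ contains a convolution. By \eqref{e:bounds} and Lemma~\ref{l:conv}, all of these have Lipschitz constant $O_\Lambda(1/A)$ on our ball.

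The same is true of \eqref{e:alpha}, apart from the term $\cN_4\cA_0u$, which is linear and bounded. Giving $\hat a$ a small fixed weight in the norm makes its contribution at most $1/4$. For large $A$, the map $\mathfrak F$ is then a contraction of the ball, with a constant that we may take to be $1/2$ by decreasing $\nu_R$ and that weight.

The Taylor series at $t=0$ of the fixed point gives a formal solution of the projected equations. Such a solution is unique. Indeed, the right hand side of \eqref{e:u} at order $g^L$ only involves lower orders, and $\cL+2B_0(v^0,\cdot)$ is injective on $\ker\cN_4$. The coefficient of $a$ at order $g^L$ is then given by \eqref{e:alpha}. So the fixed point is the Borel transform of the BPHZ series.

The iterates $\mathfrak F^i(0)$ are holomorphic in $\nu$, and as germs they do not depend on $\Lambda$ or $R$. The boundedness of $\mathfrak F$, unlike its contractivity, holds for every $R$ without further conditions on $\nu$. Each iterate can thus be continued along all paths.
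\end{proof}

We also need the Borel transforms of the insertions, but only near the origin. Choose a basis of $\cT_D$ consisting of homogeneous elements $O$.

\begin{proposition}\label{p:ins}
After decreasing $\nu_R$, the following holds for $D\le R+2$. For every $O\in\cT_D$, the function $\hat v_O$ is holomorphic on the closed unit disc. Both $\hat v_O$ and the constant term of $v_O$ have finite strong norm.
\end{proposition}

\begin{proof}
Write $v_O=O+y_O$, so that $\cN_Dy_O=0$. By Proposition~\ref{p:flow}, one has $(1-W\cN_D)\cE'v_O=0$. Since $\cJ O=(d_O-4)O+2B_0(v^0,O)$, this means that
\begin{equation}\label{e:ins}
\big(\cJ-(d_O-4)\big)y_O=(1-W\cN_D)\big(\cK v_O-2B_0(v^0,O)\big)\;.
\end{equation}
Lemma~\ref{l:res} applies with $s=d_O-4\le D-4$, $|t|\le1$ and $\delta=1$. The term $W\cN_DB_0(v^0,O)$ only involves those $y_{O'}$ for which $O'$ has more legs than $O$. We move it to the left hand side, which remains invertible by a finite induction.

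At order $g^0$ the term with $\cK$ is absent. This determines the constant terms, whose strong norms are finite also for $2\sigma$. For the remaining part we repeat the previous proof, taking suprema over the unit disc only. The terms with $\cK$ have Lipschitz constant $O(|\nu|+1/A)$, by \eqref{e:key} and Lemma~\ref{l:conv}. We thus have a contraction for small $\nu$ and large $A$. The formal solution of \eqref{e:ins} is unique as before.
\end{proof}

\section{Renormalons}\label{s:main}

Fix $\omega=2k$ with $0<\omega<R$, and set $D=\omega+4$. We use the notation of Section~\ref{s:sing}.

\subsection{Alien derivatives are local}

Define majors $\check c_O$ by the Taylor expansion
\[
\cN_D\check u=\sum_O\check c_O\,O\;.
\]
They depend on $\mu$ and $\nu$ but not on any momentum. Since $\cN_4u=0$, only elements of degree at least $6$ appear. The following is our main result.

\begin{theorem}\label{t:parisi}
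After decreasing $\nu_R$, for $|\nu|\le\nu_R$ and $|\mu|\le1$ one has
\[
\Delta_\omega\hat v\equiv\sum_{6\le d_O\le\omega+4}\check c_O\cdot v_O\;.
\]
\end{theorem}

\begin{proof}
Call a kernel-valued major \emph{local} if it is equivalent to $\sum_O\check f_O\cdot v_O$ for some scalar majors $\check f_O$. This makes sense by Proposition~\ref{p:ins}. The operators $\cE'$, $\cJ$ and $\cK$ act on majors through \eqref{e:module}, with $g^2\partial_g$ replaced by $(\omega+\zeta)/b_0$. We denote these actions by $\cE'_\omega$, $\cJ_\omega$ and $\cK_\omega$.

Apply $\Delta_\omega$ to \eqref{e:flow}. For fixed momenta and a fixed power of $\mu$, its nonlinear terms are finite sums of products of scalar series. By Theorem~\ref{t:cont}, the Leibniz rule \eqref{e:leibniz} applies to them. We obtain
\[
\cE'_\omega\check u\equiv\sum_{i=0}^2\check\alpha_i\cdot gZ_i\;.
\]
The right hand side is local, since $Z_i\in\fM_4$. Moreover,
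\[
\cE'_\omega(\check f\cdot v_O)=\check f\cdot\cE'v_O+\Big(2\mu\partial_\mu\check f-(\partial_\mu\check f)\cdot g\alpha_1-b_0^{-1}\big((\omega+\zeta)\check f\big)\cdot\alpha_0\Big)\cdot v_O\;.
\]
By Proposition~\ref{p:flow}, $\cE'_\omega$ therefore maps local majors to local majors.

We now centre $\check u$ by setting
\[
y=\check u-\sum_O\check c_O\cdot v_O\;,\qquad\text{so that}\quad\cN_Dy=0\;.
\]
Then $\cE'_\omega y$ is local, which means that $(1-W\cN_D)\cE'_\omega y\equiv0$. Since $\cN_D\cJ_\omega y=0$, this reads
\begin{equation}\label{e:y}
\cJ_\omega y=(1-W\cN_D)\cK_\omega y+H\;,
\end{equation}
where $\cN_DH=0$ and each component of $H$ is holomorphic on $|\zeta|\le\rho$.

Replace $\sigma$ by $\sigma'=\sigma e^{-R}/2$. On compact subsets of the sector, $y$ then has finite strong norm, by Theorem~\ref{t:cont} and Proposition~\ref{p:ins}. The other terms of \eqref{e:y} have finite weak norm there. For the terms $\cL u$ and $\cL v_O$, this follows from \eqref{e:u} and \eqref{e:ins}. By the maximum principle, applied to each component, $H$ has finite weak norm on the whole disc.

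The essential point is that centring has removed the singularity. On $\ker\cN_D$, Lemma~\ref{l:res} only excludes the points $D-2=\omega+2,\ \omega+4,\ldots$. So $\cR_{0,\omega+\zeta}$ is holomorphic and bounded for $|\zeta|\le\rho$, and \eqref{e:y} becomes the linear Volterra equation
\begin{equation}\label{e:volterra}
y=\cR_{0,\omega+\zeta}\big[(1-W\cN_D)\cK_\omega y+H\big]\;.
\end{equation}

We solve it on the disc, integrating along segments that start at $-\rho$. In the strong and weak norms, give the component with $2n$ legs the weight $e^{-(A+n)|\zeta+\rho|}$. Integration then gains a factor $1/(A+n)$, and every term of $\cK_\omega$ contains an integration. As in \eqref{e:key}, the linear part of \eqref{e:volterra} has norm $O(|\nu|+1/A)$. For small $\nu$ and large $A$, there is thus a solution $\tilde y$ that is holomorphic on the disc.

The same estimate shows that the solution is unique on the convex set $\{|\zeta|\le\rho,\ |\zeta+\rho|\le\rho/2\}$. Hence $y=\tilde y$ on this set, and by analytic continuation on the whole sector. This shows that $y\equiv0$.
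\end{proof}

\begin{remark}
For $k=1$ the definition \eqref{e:alien} involves a single path. The theorem then says that, near $t=2$, each $\hat v_n$ is a holomorphic function plus finitely many convolutions of universal singularities with the insertions of operators of dimension six.
\end{remark}

\subsection{The coefficients do not vanish}

We now set $\mu=1$, so that $G=1/(p^2+1)$. Let
\[
\Gamma(p)=\frac{v_2(p,-p,0,0)}{\big(1-G(p)\,v_1(p,-p)\big)^2}\;,\qquad\Gamma_k=(\nabla_p^2)^k\,\Gamma(0)\;.
\]
Then $g\Gamma$ is the one-particle irreducible four-point function at these momenta. Since $v_1=O(p^4)$, the series $\Gamma_k$ is a polynomial in the coefficients of $\cN_Dv$. Theorem~\ref{t:cont} therefore applies to $\hat\Gamma_k$.

\begin{theorem}\label{t:nonzero}
After decreasing $\nu_R$, the following holds for $0<|\nu|\le\nu_R$. The continuation of $\hat\Gamma_k$ along each path $\gamma_e$ is singular at $\omega=2k$, and $\Delta_\omega\hat\Gamma_k\not\equiv0$. In particular, the singularities $\check c_O$ do not all vanish.
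\end{theorem}

\begin{proof}
We first compute $\Gamma$ to first order in $\nu$, with a cutoff in place. Draw each vertex as a dashed edge joining two index lines, and shrink each index line to a point. The power of $\nu$ is the number of independent cycles of the resulting connected graph.

At order $\nu^0$ this graph is a tree. The mass counterterm cancels the tadpoles, and the chains of bubbles sum to
\[
U(q)=\frac g{1+g(\Pi(q)-\Pi(0))}\;,\qquad\Pi(q)=\int_{q'}G(q')\,G(q'+q)\;.
\]
An irreducible graph with tree structure does not depend on $p$. So $\Gamma=1$ for $\nu=0$, and counterterms of order $\nu$ only contribute constants at first order.

A graph with one cycle depends on $p$ only if the cycle passes through the index line carrying $p$. The other open index line is then in one of three positions. It is attached to the first line by a chain $U(0)=g$, or it is attached by such a chain to a bubble of the cycle, or it lies on the cycle. These terms are obtained from the exchange self-energy $2\nu\int_qU(q)G(p+q)$ by differentiating with respect to a constant background $\phi^2/N$. This shifts the squared mass at rate $g$, and in addition shifts $1/U$ at rate $2G(q)$. Up to a constant, we thus have
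\[
g\,\partial_\nu\Gamma(p)\big|_{\nu=0}=-2\int_q\Big[g\,U(q)\,G(p+q)^2+U(q)^2\big(g\dot\Pi(q)+2G(q)\big)\,G(p+q)\Big]\;.
\]
Here $\dot\Pi(q)=-2\int_{q'}G(q')^2G(q'+q)$ is the derivative of $\Pi$ with respect to the squared mass.

Write $x=q^2$, so that $\dot\Pi=O(x^{-1}\log x)$ for large $x$. After applying $(\nabla_p^2)^k$, the integrand at each order in $g$ is bounded by $x^{-3}$ times a power of $\log x$, uniformly in the cutoff. We can therefore remove the cutoff, and obtain
\begin{equation}\label{e:first}
\partial_\nu\Gamma_k\big|_{\nu=0}=-2\int_q\Big[U\,(\nabla^2)^k(G^2)+\big(U^2\dot\Pi+2g^{-1}U^2G\big)(\nabla^2)^kG\Big]\;.
\end{equation}
We have $\Pi(q)-\Pi(0)=-\lambda(x)/(16\pi^2)$, where
\[
\lambda(x)=\int_0^1\log\big(1+y(1-y)x\big)\,dy=\log x-2+O(x^{-1}\log x)\;.
\]
For $\nu=0$, the Borel transforms of $U$, $U^2$ and $g^{-1}U^2$ are $8\pi^2e^{t\lambda/2}$ times $1$, $8\pi^2t$ and $1+t\lambda/2$ respectively.

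In four dimensions $\nabla^2x^{-i}=4i(i-1)x^{-i-1}$. Hence
\[
(\nabla^2)^k(G^2)=\kappa_kx^{-k-2}+O(x^{-k-3})\;,\qquad(\nabla^2)^kG=O(x^{-k-2})\;,
\]
with $\kappa_k=4^kk!\,(k+1)!$. The measure in \eqref{e:first} is $x\,dx/(16\pi^2)$. Since $\Gamma_k=0$ for $\nu=0$, the dependence of $b_0$ on $\nu$ does not contribute at first order. Up to a function that is holomorphic for $\operatorname{Re}t<2k+2$, we find
\[
\partial_\nu\hat\Gamma_k(t)\big|_{\nu=0}=-\kappa_ke^{-t}\int_1^\infty x^{t/2-k-1}\,dx=\frac{2\kappa_ke^{-t}}{t-2k}\;.
\]

Let $I_e(\nu)$ be the integral of the continuation of $\hat\Gamma_k$ along $\gamma_e$, taken over $t=\omega-\rho e^{i\vartheta}$ with $-\pi\le\vartheta\le\pi$. By Theorem~\ref{t:cont}, $I_e$ is holomorphic for $|\nu|<\nu_R$. We have just shown that
\[
I_e(\nu)=4\pi i\,\kappa_ke^{-2k}\,\nu+O(\nu^2)\;.
\]
The weights in \eqref{e:alien} sum to $1$. For small $\nu\neq0$, neither the $I_e$ nor their weighted sum vanishes. If the corresponding function were regular at $\omega$, it would be holomorphic on the disc $|t-\omega|\le\rho$, and its integral would be zero. This proves the first two claims. The last one follows from \eqref{e:leibniz}.
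\end{proof}

Taking $\mu=1$ and $N_R\ge1/\nu_R$ yields the three statements of the introduction.

\begin{remark}
For $k=1$, Theorems~\ref{t:cont} and~\ref{t:nonzero} show that the lower bound of \cite{DFR} on the Borel radius is sharp for large $N$. The series $\Gamma_1$ then diverges, and it is not Borel summable in the direction of positive coupling.
\end{remark}

\begin{remark}
Our estimates are uniform on a complex disc in $\nu$, so we may take Taylor coefficients at $\nu=0$. The continuation property and the formula of Theorem~\ref{t:parisi} thus hold at each order in $1/N$ for all $R$ at once, in agreement with \cite{BD}.
\end{remark}

\appendix
\section{Symbolic index}

\begin{center}
\begin{tabular}{lll}
\toprule
Symbol&Meaning&Section\\
\midrule
$\cA_C$, $B_C$&Loop and tree parts of the heat operator&3.2\\
$b_0$, $\nu$&One-loop coefficient and $1/N$&1.2\\
$\cE$, $\cE'$&Flow equation and its linearisation&4.1\\
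$\hat f$, $\check f$&Borel transform and its major at $\omega$&1.2, 2.2\\
$\cJ$, $\cK$&Main and remaining parts of $\cE'$&4.1\\
$\cL$&Grading by degree, with $\mu$ of degree two&4.1\\
$\fM_D$, $W$&Local insertions and the map $O\mapsto v_O$&3.1\\
$\cN_D$, $\cT_D$&Taylor projection and local kernels of degree at most $D$&3.1\\
$\cR_{s,t}$&Resolvent on $\ker\cN_D$&4.2\\
$v$, $v^0$, $u$&BPHZ kernels, their tree part, and $v-v^0$&3.1, 4.1\\
\bottomrule
\end{tabular}
\end{center}

\begin{thebibliography}{MNRS87}
\small
\bibitem[BC18]{BC} M.~P. Bellon and P.~J. Clavier. Alien calculus and a Schwinger--Dyson equation: two-point function with a nonperturbative mass scale. \emph{Lett. Math. Phys.} \textbf{108} (2018), 391--412.
\bibitem[BD84]{BD} M.~C. Berg\`ere and F.~David. Ambiguities of renormalized $\phi^4_4$ field theory and the singularities of its Borel transform. \emph{Phys. Lett. B} \textbf{135} (1984), 412--416.
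\bibitem[Ben99]{Ben} M.~Beneke. Renormalons. \emph{Phys. Rep.} \textbf{317} (1999), 1--142.
\bibitem[BHZ19]{BHZ} Y.~Bruned, M.~Hairer and L.~Zambotti. Algebraic renormalisation of regularity structures. \emph{Invent. Math.} \textbf{215} (2019), 1039--1156.
\bibitem[BP25]{BP} P.-H. Balduf and E.~Panzer. Renormalized tropical field theory. arXiv:2512.21091.
\bibitem[dCR81]{dCR} C.~de Calan and V.~Rivasseau. Local existence of the Borel transform in Euclidean $\Phi^4_4$. \emph{Comm. Math. Phys.} \textbf{82} (1981), 69--100.
\bibitem[DFR88]{DFR} F.~David, J.~Feldman and V.~Rivasseau. On the large order behavior of $\phi^4_4$. \emph{Comm. Math. Phys.} \textbf{116} (1988), 215--233.
\bibitem[\'Eca81]{Eca} J.~\'Ecalle. \emph{Les fonctions r\'esurgentes}, I--III. Publ. Math. d'Orsay, 1981--1985.
\bibitem[Hai18]{Hai} M.~Hairer. An analyst's take on the BPHZ theorem. \emph{Abel Symp.} \textbf{13}, Springer, 2018. arXiv:1704.08634.
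\bibitem[Kel94]{Kel} G.~Keller. Local Borel summability of Euclidean $\Phi^4_4$: a simple proof via differential flow equations. \emph{Comm. Math. Phys.} \textbf{161} (1994), 311--323.
\bibitem[Kop10]{Kop} C.~Kopper. On the local Borel transform of perturbation theory. \emph{Comm. Math. Phys.} \textbf{295} (2010), 669--699.
\bibitem[Lau77]{Lau} B.~Lautrup. On high order estimates in QED. \emph{Phys. Lett. B} \textbf{69} (1977), 109--111.
\bibitem[Low71]{Low} J.~H. Lowenstein. Differential vertex operations in Lagrangian field theory. \emph{Comm. Math. Phys.} \textbf{24} (1971), 1--21.
\bibitem[MNRS87]{MNRS} J.~Magnen, F.~Nicol\`o, V.~Rivasseau and R.~S\'en\'eor. A Lipatov bound for $\phi^4_4$ Euclidean field theory. \emph{Comm. Math. Phys.} \textbf{108} (1987), 257--289.
\bibitem[Par78]{Par} G.~Parisi. Singularities of the Borel transform in renormalizable theories. \emph{Phys. Lett. B} \textbf{76} (1978), 65--66.
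\bibitem[Pol84]{Pol} J.~Polchinski. Renormalization and effective Lagrangians. \emph{Nucl. Phys. B} \textbf{231} (1984), 269--295.
\bibitem[Sau06]{Sau06} D.~Sauzin. Resurgent functions and splitting problems. \emph{RIMS K\^oky\^uroku} \textbf{1493} (2006), 48--117.
\bibitem[Sau15]{Sau15} D.~Sauzin. Nonlinear analysis with resurgent functions. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{48} (2015), 667--702.
\bibitem[Sus05]{Sus} I.~M. Suslov. Divergent perturbation series. arXiv:hep-ph/0510142.
\bibitem[tH79]{tH} G.~'t Hooft. Can we make sense out of ``quantum chromodynamics''? In \emph{The Whys of Subnuclear Physics} (Erice, 1977), 943--982. Plenum, 1979.
\bibitem[Wie97]{Wie} C.~Wieczerkowski. The renormalized $\phi^4_4$ trajectory by perturbation theory in the running coupling. \emph{Nucl. Phys. B} \textbf{488} (1997).
\bibitem[Zim69]{Zim69} W.~Zimmermann. Convergence of Bogoliubov's method of renormalization in momentum space. \emph{Comm. Math. Phys.} \textbf{15} (1969), 208--234.
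\bibitem[Zim73]{Zim73} W.~Zimmermann. Composite operators in the perturbation theory of renormalizable interactions. \emph{Ann. Physics} \textbf{77} (1973), 536--569.
\end{thebibliography}
\end{document}
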